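\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator*{\avg}{avg}

\title{A polynomial lower bound for learning coarse correlated equilibrium in extensive-form games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many iterations computationally efficient learners need to reach an approximate coarse correlated equilibrium (CCE) of an extensive-form game.

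We prove that there are absolute constants $\eps,c>0$ such that, unless $\PPAD\subseteq\FP$, polynomial-time learning dynamics need more than $N^c$ iterations to reach an $\eps$-CCE of games with $N$ nodes. Since $O(N)$ iterations suffice, the iteration complexity is $N^{\Theta(1)}$. The best previous bound, due to Peng and Rubinstein, was $2^{\log^{1-o(1)}N}$, and it assumed that $\PPAD$ has no quasipolynomial-time algorithms. Their games have three players. Ours have $O(\log N)$ players, all but two of whom move at most once.
\end{abstract}

\section{Introduction}

When every player of a repeated game has small external regret, the average of their play is an approximate {\em coarse correlated equilibrium} (CCE). For constant accuracy, multiplicative weights gets there after logarithmically many iterations in a normal-form game. In an extensive-form game with $N$ nodes it takes $O(N)$ iterations, each computable in polynomial time~\cite{FLLK22}. Anagnostides, Kalavasis, Sandholm and Zampetakis~\cite{AKSZ24} gave the first superpolylogarithmic lower bound and left open whether polynomially many iterations are necessary.

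\paragraph{A polynomial lower bound}
Peng and Rubinstein~\cite{PR24} proved that $2^{\log^{1-o(1)}N}$ iterations are necessary, unless $\PPAD$ can be solved in quasipolynomial time. This still allows dynamics that converge in $N^{o(1)}$ iterations. We give a new reduction, which improves on theirs in two ways.
\begin{itemize}
\item The lower bound becomes $N^{\Omega(1)}$, which removes the $o(1)$ term.
\item The assumption becomes $\PPAD\not\subseteq\FP$. It cannot be weakened further, because approximate Nash equilibrium of extensive-form games is in $\PPAD$~\cite{Ete21}.
\end{itemize}

\begin{theorem}\label{thm:main}
There are absolute constants $\eps,c>0$ with the following property. Unless $\PPAD\subseteq\FP$, no polynomial-time learning dynamics reaches an $\eps$-CCE within $N^c$ iterations in all extensive-form games with $N$ nodes and $O(\log N)$ players.
\end{theorem}

The number $|\mI|$ of information sets is at most $N$, so the bound also holds with $|\mI|$ in place of $N$. It applies to correlated equilibrium as well, where $N^{O(1/\eps)}$ iterations suffice~\cite{PR24b,DDFG24}. For small constant $\eps$, the iteration complexity of both notions is therefore $N^{\Theta(1)}$.

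\paragraph{What remains open}
The bound of~\cite{PR24} holds for three players, and Theorem~\ref{thm:main} does not improve it in that special case. We do not know whether a constant number of players can force polynomially many iterations. Our exponent $c$ is also small, and we do not know whether it can approach $1$.

\subsection{A brief overview of our approach}

\paragraph{Previous approach}
After $T$ iterations, the average play is a mixture of $T$ product distributions, that is, it has {\em rank} $T$. Following~\cite{FGK23}, the papers \cite{AKSZ24,PR24} show that a low rank CCE is hard to compute. They repeat a hard game of size $n$ for $H\approx\log T$ rounds. The players gradually learn which component of the mixture is being played, so most rounds are nearly uncorrelated. A {\em Kibitzer}~\cite{BCI10} removes the equilibria that rest on threats. Each round multiplies the size of the tree by $\poly(n)$, and so $\log T\approx\log N/\log n$.

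\paragraph{Our approach}
We make each round multiply the size of the tree by a constant, on average. The hard problem is to find an approximate fixed point of a map $F$ on $[-1,1]^\Omega$, where $|\Omega|=\poly(n)$. There are three ideas.
\begin{description}
\item[Players who move once] We cannot afford a fresh coordinate of $\Omega$ in each round, so the coordinates are generated from short keys. A player who saw many of them could recover the key. We therefore put each question to a new player, a {\em proposer}. The average answers of the proposers of round $j$ form a vector $X_j$. An answer is either shown to others or scored, never both, so a proposer cannot be threatened. A {\em Publisher} learns $X_j$ from the answers shown to her and must report $F(X_j)$. Proposers are paid for matching her report.

\item[Independent keys] The proposers must also learn, so they see samples of past reports at coordinates given by private keys. The danger is that private information can act as a correlating device, at no cost in rank. To prevent this we use many independent keys, and we make each report a function of one codeword and a short public label. A codeword on which most key holders agree has little entropy, and hence the reports are predictable.

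\item[A short audit] Kibitzer audits one random report. The audit must verify a computation on an encoded $n$-bit string, using $O(\log n)$ bits of play and $O(1)$ questions to proposers. We construct a code in which two competing players can establish any message bit within this budget.
\end{description}

\subsection{Related work}

\paragraph{Low rank equilibria}
Chen, Daskalakis, Farina, Golowich and Platanos~\cite{CDFGP26} compute an $\eps$-CCE of rank $O(1/\eps)$ in polynomial time for two-player extensive-form games. So rank lower bounds of our kind need at least three players. For three-player normal-form games, they prove $\PPAD$-hardness for constant rank, and hardness for rank $\exp(\log^a N)$, $a<1$, under the quasipolynomial assumption. Both results require vanishing $\eps$. The paper~\cite{ADF26} rules out correlated equilibria of polynomial support in concave and polytope games, also for vanishing $\eps$. Parts of these two papers rely on the PCP-for-$\PPAD$ conjecture, a proof of which was announced in~\cite{Ope26}. We do not use it.

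\paragraph{Origins of the techniques}
The map $F$ is a variant of the path embeddings of Hirsch, Papadimitriou and Vavasis~\cite{HPV89} and Rubinstein~\cite{Rub16}. The audit is a refereed game in the sense of Feige and Kilian~\cite{FK97}, and our code iterates the expander encoding of~\cite{ABNNR92} with the Hadamard code. The key generator uses the sampling and recycling ideas of~\cite{New91,NZ96}. The first step of Lemma~\ref{lem:entropy} is in the spirit of correlation rounding~\cite{BRS11}.

\section{Preliminary}

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$, and $\avg$ denotes a uniform average. Norms and inner products are normalized: $\|f\|^2=\avg_u f(u)^2$. Entropy $\Ent$, mutual information $\Inf$ and the binary entropy function $h$ use natural logarithms.

\subsection{Extensive-form game}

A game is an explicitly given tree with $N$ nodes, with chance moves made by Nature and utilities $U_i\in[0,1]$ at the leaves. The decision nodes of each player are partitioned into information sets, and all players have perfect recall. A {\em behaviour strategy} assigns a distribution over actions to each information set of a player. By Kuhn's theorem, behaviour strategies suffice for studying CCE.

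\begin{definition}[CCE and rank]
A distribution $\mu$ over strategy profiles is an {\em $\eps$-CCE} if $U_i(\mu)\ge U_i(s_i,\mu_{-i})-\eps$ for every player $i$ and strategy $s_i$. It has {\em rank} at most $T$ if it is given as a mixture, with arbitrary weights, of $T$ profiles of behaviour strategies. We call these profiles its {\em components}.
\end{definition}

A {\em polynomial-time learning dynamics} is any algorithm, even a centralized one, that outputs one profile of behaviour strategies per iteration and spends polynomial time on each. It reaches an $\eps$-CCE when a mixture of its outputs is one.

\subsection{Useful tools}

\paragraph{No-regret learning}
We use the standard bound for multiplicative weights.

\begin{lemma}[\cite{CBL06}]\label{lem:mwu}
Suppose $G$ experts incur losses in $[0,4]$ for $H$ rounds. In each round, weight every expert proportionally to $\exp(-\eta\cdot\text{its past loss})$. Then the total weighted loss exceeds the total loss of any expert by at most $(\ln G)/\eta+2\eta H$.
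\end{lemma}

\paragraph{Samplers and expanders}
We need two explicit objects.

\begin{lemma}[\cite{Zuc97,GUV09}]\label{lem:sampler}
There is a polynomial-time map from $O(m+\log\frac1{\nu\zeta})$ random bits to a list of $\poly(m,1/\nu,\log\frac1\zeta)$ points of $\{0,1\}^m$, whose length is a power of two, with the following property. For each $f:\{0,1\}^m\to[0,1]$, the average of $f$ on the list is within $\nu$ of its mean with probability at least $1-\zeta$.
\end{lemma}

\begin{lemma}[see \cite{HLW06}]\label{lem:expander}
There is a constant $d_0$ such that, for every power of two $m$, one can construct in time $\poly(m)$ a $d_0$-regular multigraph on $m$ vertices whose nontrivial normalized eigenvalues have absolute value at most $1/8$.
\end{lemma}

\paragraph{End-of-Line}
We use a version given by formulas instead of circuits. It is essentially known~\cite{Rub16}, and Appendix~\ref{app} contains a short proof.

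\begin{lemma}\label{lem:eol}
The following problem is $\PPAD$-hard. We are given a directed graph on $\{0,1\}^n$ with indegrees and outdegrees at most one, and a source $v_0$ that starts a path of at least three edges. The graph is described by Boolean formulas for the existence, and for each bit, of the successor and the predecessor of a vertex. The task is to find a {\em solution}: a vertex other than $v_0$ whose indegree and outdegree differ.
\end{lemma}

By padding, we assume that $n$ is a large power of two and that the formulas have size $\poly(n)$.

\section{Lower bound for extensive-form game}\label{sec:lower}

We derive Theorem~\ref{thm:main} from the hardness of low rank CCE.

\begin{theorem}\label{thm:rank}
There are absolute constants $\eps,c>0$ such that finding an $\eps$-CCE of rank at most $N^c$ in an extensive-form game with $N$ nodes is $\PPAD$-hard. This holds even for games with $O(\log N)$ players, all but two of whom move at most once.
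\end{theorem}

\subsection{Building blocks}

Fix an instance of Lemma~\ref{lem:eol}. The three lemmas of this subsection are proved in Appendix~\ref{app}.

\paragraph{A code with refereed decoding}
Let $Q$ be a finite set. A {\em decoding game} is a perfect-information game, with chance moves, between a prover and a challenger. Each leaf carries a position $q\in Q$ and a sign $\chi\in\{\pm1\}$. When the game is played {\em against} a word $Y\in[-1,1]^Q$, the prover wins at that leaf with probability $(1+\chi Y(q))/2$.

\begin{lemma}\label{lem:code}
In time $\poly(n)$ one can construct a code $v\mapsto c_v\in\{\pm1\}^Q$ on $\{0,1\}^n$, and a decoding game $\mathcal D(i,b)$ for each $i\in[n]$ and $b\in\{0,1\}$. Here $|Q|$ is a power of two, and each coordinate of $c_v$ is a parity of bits of $v$. There is also a polynomial-time map $\Dec:[-1,1]^Q\to\{0,1\}^n$ such that:
\begin{enumerate}[label=(\alph*)]
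\item For all $v$ and $i$, the prover has a strategy in $\mathcal D(i,v_i)$ that wins against every $Y$ with probability at least $1-2\|Y-c_v\|$.
\item For all $Y'$ and $i$, the challenger has a strategy in $\mathcal D(i,1-\Dec(Y')_i)$ under which the prover wins against every $Y$ with probability at most $1/2+2\|Y-Y'\|$.
\item If $\|Y-c_v\|<1/4$ then $\Dec(Y)=v$. In particular, $\|c_v-c_w\|\ge1/2$ for $v\ne w$.
\end{enumerate}
\end{lemma}

\paragraph{A hard map}
Let $\Omega=[4]\times Q$, and split $X\in[-1,1]^\Omega$ into blocks $X^1,\dots,X^4$. For an edge $e=(v,w)$ put $m_e(\tau)=(1-\tau)c_v+\tau c_w$. For $s\in[0,1]$ define the {\em path point}
\[
x(e,s)=\big(m_e(\min\{2s,1\}),\ m_e(\max\{2s-1,0\}),\ \cos2\pi s,\ \sin2\pi s\big),
\]
whose last two blocks are constant. Consecutive edges join continuously, so the path points form curves. We measure positions along a curve by giving each edge length one. Let $e_0$ be the edge leaving $v_0$, and let $o$ be the path point at the end of the following edge.

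For $s\le1/2$, put $r(s)=2$ and call $v$ the {\em anchor} of $e$. For $s>1/2$, put $r(s)=1$ and call $w$ the anchor. In both cases, block $r(s)$ of $x(e,s)$ is the codeword of the anchor. Given $s$, the anchor determines $e$.

Let $\alpha\le10^{-3}$ be a small absolute constant. For $d\ge0$ set
\[
\sigma(d)=\max\Big\{\frac14-\frac d{2\alpha},-\frac14\Big\},\qquad
\lambda(d)=\min\Big\{1,\max\Big\{2-\frac d\alpha,0\Big\}\Big\}.
\]
Move $x(e,s)$ along its curve by the signed amount $\sigma(d)$, stopping if the curve ends. If the result lies before $o$ on the curve of $v_0$, replace it by $o$. Call the outcome $x'$, and put
\[
\Psi(e,s,d)=\lambda(d)x'+(1-\lambda(d))o.
\]
The {\em phase} $\theta(X)\in[0,1)$ is the angle of the vector $(\avg X^3,\avg X^4)$ divided by $2\pi$, or $0$ if this vector vanishes. Let $D(X)=\min_e\|X-x(e,\theta(X))\|$, let $e(X)$ be a minimizer, and define
\[
F(X)=\Psi(e(X),\theta(X),D(X)).
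\]
Note that $F(X)\ne o$ implies $D(X)<2\alpha$ and $e(X)\neq e_0$.

We call $X$ {\em solved} if it is within $10\alpha$ of a path point whose edge contains a solution. For $s\in[0,1]$ and $d\in[0,3\alpha]$, we say that $e$ {\em $\tau$-fits} $(X;s,d)$ if
\[
|s-\theta(X)|\le\tau\ \text{ modulo }1\qquad\text{and}\qquad\big|\,\|X-x(e,s)\|-d\,\big|\le\tau .
\]
In error terms, $O(\cdot)$ hides only absolute constants, such as $\alpha$.

\begin{lemma}\label{lem:map}
There is an absolute constant $\gamma>0$ such that the following hold for $\tau\le\alpha$.
\begin{enumerate}[label=(\alph*)]
\item At most one edge $\tau$-fits $(X;s,d)$. Such an edge $(\tau+O(\|X-X'\|))$-fits $(X';s,d)$ for every $X'$.
\item If $X$ is unsolved and $e$ $\tau$-fits $(X;s,d)$, then $\|\Psi(e,s,d)-F(X)\|=O(\tau)$. If also $e\ne e_0$, then $D(X)\le d+5\tau$.
\item If $X$ and $X'$ are unsolved, then $\|F(X)-F(X')\|=O(\|X-X'\|)$.
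\item If $X$ is unsolved, then $\|X-F(X)\|\ge\gamma$.
\end{enumerate}
\end{lemma}

\paragraph{Online regression with a short key}
A {\em table} consists of expert predictions $f_{g,j}$ and targets $a_{j,i}$, all in $[-1,1]^\Omega$, for $g\in[G]$, $j\in[H]$ and $i\in[K]$. Given points $u_{j,i}\in\Omega$, the true and empirical losses of $y$ in round $j$ are
\[
L_j(y)=\avg_i\|y-a_{j,i}\|^2,\qquad \hat L_j(y)=\avg_i\big(y(u_{j,i})-a_{j,i}(u_{j,i})\big)^2 .
\]
The {\em learner} with rate $\eta$ predicts the mixture $y_j$ of the $f_{g,j}$ with weights proportional to $\exp(-\eta\sum_{j'<j}\hat L_{j'}(f_{g,j'}))$. It sees the targets only through their values at the points of earlier rounds.

\begin{lemma}\label{lem:key}
For all constants $\eta\in(0,1)$ and $C\ge1$ there is a constant $K$ such that the following holds for all large $H\ge\log_2|\Omega|$. There is a polynomial-time map from keys of $O_{\eta,C}(H)$ bits to points $(u_{j,i})$ such that, for every table with $G\le\exp(\eta^2H)$,
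\[
\sum_jL_j(y_j)\le\min_g\sum_jL_j(f_{g,j})+O(\eta)H
\]
with probability at least $1-\exp(-CH)$ over a uniform key.
\end{lemma}

\subsection{Construction}

\paragraph{Parameters}
Let $H=\log_2|\Omega|=\Theta(\log n)$. We fix constants in the order
\[
\eta,\ K_1,\ M,\ \xi,\ K_2,\ B,\ R,\ \delta,\ \eps .
\]
Each of $\eta,\xi,\delta,\eps$ is small enough, and each of $M,B,R$ is large enough, in terms of $\alpha$, $\gamma$ and the earlier constants. We take $1/\eta$ and $\alpha/\eta$ to be integers.

Let $\Sigma=\eta\mathbb Z\cap[-1,1]$. A {\em label} is either $\bot$ or a pair $(s,d)\in[0,1]\times[0,3\alpha]$ of multiples of $\eta$, and $\Lambda$ is the set of labels. For $\ell=(s,d)$, let $Z(\ell,e)$ be $\Psi(e,s,d)$ with each entry rounded to $\Sigma$.

We use Lemma~\ref{lem:key} twice. {\em Group keys} have rate $\eta$ and $C=\ln|\Lambda|+2$, and give $K_1$ points per round. The {\em probe key} has rate $\xi^3$ and $C=\ln|\Lambda|+MK_1\ln|\Sigma|+1$, and gives $K_2$ points per round.

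\paragraph{Players and probes}
The players are Publisher, Kibitzer, and $R$ proposers for each round $j\in[H]$ and group $k\in[M]$. To {\em probe round $j$ at $u\in\Omega$}, Nature secretly picks a uniformly random proposer of round $j$ who has not yet moved. That proposer gives an answer in $\Sigma$.

\paragraph{The game}
The game $\Gamma$ has five stages.
\begin{enumerate}
\item {\em Keys.} Nature draws independent group keys $W_1,\dots,W_M$ and a probe key $W_0$. The key $W_k$ gives points $w_{j,k,i}$ for $i\in[K_1]$, and $W_0$ gives points $u_{j,i}$ for $i\in[K_2]$.
\item {\em Rounds.} For $j=1,\dots,H$, Publisher announces a label $\ell_j$ and a value $z_{j,k,i}\in\Sigma$ for each point $w_{j,k,i}$. Nature then probes round $j$ at each $u_{j,i}$.
\item {\em Targets.} Nature draws a uniform $u^*\in\Omega$. For each $j$, Publisher announces a value $z_j^*\in\Sigma$ for the point $u^*$.
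\item {\em Audit.} Nature draws a uniform $J\in[H]$, and round $J$ is audited as described below. The winner gets utility $1$ and the loser gets $0$.
\item {\em Scoring.} Nature probes each round $j$ at $u^*$. The proposer who is picked is {\em scored}: for the answer $b$ she gets $1-(b-z_j^*)^2/4$. All other proposers get $0$.
\end{enumerate}
The {\em report} of round $j$ consists of $\ell_j$, the values $z_{j,k,i}$ and $z_j^*$. When $\ell_j=\bot$, the rules force all these values to be those of $o$.

Publisher and Kibitzer observe everything except the identities of the probed proposers. A proposer of round $j$ and group $k$ observes only the point $u$, the key $W_k$, and the labels $\ell_{j'}$ and values $z_{j',k,i}$ for $j'<j$. In particular, she is not told in which stage she is probed.

\paragraph{The audit}
If $\ell_J\ne\bot$, then Publisher is the prover and $\ell=\ell_J$. Otherwise Kibitzer is the prover, and he picks a label $\ell=(s,d)$ with $d\le5\alpha/2$. The other player is the challenger. Write $\ell=(s,d)$ and $r=r(s)$.
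\begin{enumerate}[label=(\roman*)]
\item Nature draws $B$ independent uniform points $u\in\Omega$ and probes round $J$ twice at each, getting answers $b,b'$. The mean of block $m\in\{3,4\}$ is estimated by averaging $4b\cdot\mathbf 1[u\text{ is in block }m]$. The squared distance to $x(e,s)$ is estimated by averaging $(b-x(e,s)(u))(b'-x(e,s)(u))$ and taking the positive part. An edge $e$ {\em passes} if the resulting estimates of phase and distance satisfy the two inequalities of a $3\eta$-fit.

\item Let $\varphi(v)$ state that $v$ is the anchor of an edge $e$ that passes, with one further condition. If Publisher is the prover, all values in report $J$ must agree with $Z(\ell,e)$. If Kibitzer is the prover, $e$ must differ from $e_0$.

This statement depends on $O(1)$ code bits, edge tests and equality tests for vertices within two steps of $v$. So it has a formula of size $\poly(n)$ with negations only at the leaves. The players walk down this formula, the prover choosing at OR gates and the challenger at AND gates, until they reach a literal ``$v_i=b$''.

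\item They play $\mathcal D(i,b)$ $B$ times in sequence. At a leaf $(q,\chi)$, Nature probes round $J$ at $(r,q)$, gets an answer $y$, and awards the play to the prover with probability $(1+\chi y)/2$. The prover wins the audit by winning at least $3B/4$ plays.
\end{enumerate}

The game has perfect recall and $MRH+2$ players. The keys have $O(H)$ bits. Apart from the choice of $u^*$, stages 2, 3 and 5 consist of $O(H)$ moves with $O(1)$ options each. The audit has size $\poly(n)$. Hence $N=2^{\Theta(H)}=\poly(n)$, and $\Gamma$ can be built in polynomial time.

\paragraph{Notation}
Let $\mu$ be an $\eps$-CCE of $\Gamma$ of rank $T\le\exp(\delta H)$, and let $t\in[T]$ be the random component. Given $t$, the group keys and the announcements before round $j$, let $Y_{j,k}(u)$ be the expected answer at $u$ of a uniformly random proposer of round $j$ and group $k$. The {\em state} of round $j$ is
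\[
X_j=\avg_kY_{j,k}.
\]
Each round is probed at most $K_2+3B+1$ times. Since $R$ is large, conditionally on $t$ and the entire past, a probe of round $j$ at $u$ has mean within $\xi$ of $X_j(u)$, and it picks each group with probability at most $2/M$.

A report with $\ell_j=\bot$ is {\em valid} if $F(X_j)=o$. A report with $\ell_j\ne\bot$ is valid if some edge $e$ $4\eta$-fits $(X_j;\ell_j)$ and all reported values agree with $Z(\ell_j,e)$.

In the next two subsections we assume, toward a contradiction:
\begin{equation}\label{eq:unsolved}
\text{$X_j$ is unsolved for all $t$, $j$, group keys and earlier announcements.}
\end{equation}

\subsection{Analysis of Publisher and Kibitzer}

We first show that these two players can estimate the state without knowing $t$.

\begin{lemma}\label{lem:estimate}
There are estimates $\hat X_j$, determined by what Publisher and Kibitzer see before round $j$, with the following property. If the proposers follow $\mu$, then however the other two players act, $\Pr[\|\hat X_J-X_J\|>\xi]=O(\xi)$.
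\end{lemma}

\begin{proof}
Draw in advance $t$, the group keys, a pure strategy for each proposer, and the identities of the proposers probed in stage 2. All of these are independent of $W_0$. Let $f_{g,j}$ be the state of round $j$ under component $g$, for the actual keys and announcements. Let $a_{j,i}(u)$ be the answer that the $i$-th probed proposer of round $j$ would give at $u$. Let $\hat X_j$ be the prediction of the learner with rate $\xi^3$. Both players can compute it.

Given what was drawn in advance, the table depends only on the announcements of stage 2. These have at most $(|\Lambda||\Sigma|^{MK_1})^H$ possible values. Apply Lemma~\ref{lem:key} with a union bound over them, using $\delta\le\xi^6$ and $f_{t,j}=X_j$. With probability $1-\exp(-H)$,
\[
\sum_j\big(L_j(\hat X_j)-L_j(X_j)\big)\le O(\xi^3)H .
\]
Conditionally on $t$, the keys and the earlier rounds, the function $a_{j,i}$ has mean $X_j$. So the $j$-th summand has expectation $\E\|\hat X_j-X_j\|^2$. Thus $\E\|\hat X_J-X_J\|^2=O(\xi^3)$, and Markov's inequality finishes the proof.
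\end{proof}

Let $\xi_j$ be the probability under $\mu$ that report $j$ is invalid.

\begin{lemma}[Valid reports]\label{lem:valid}
We have $\avg_j\xi_j=O(\xi)$.
\end{lemma}

\begin{proof}
Write $X=X_J$ and $\hat X=\hat X_J$, and suppose that $\|\hat X-X\|\le\xi$. By Lemma~\ref{lem:map}(a), passing between $X$ and $\hat X$ worsens a fit by at most $\eta/2$. We record four facts.

{\em Testing.} Fix an edge before step (i). By Azuma's inequality, with probability $1-\xi$ the block means and the squared distance are estimated within $O(\xi)$. The phase is Lipschitz in the block means when $X$ is within $4\alpha$ of a path point. So in this event the edge passes if it $2\eta$-fits $(X;\ell)$, and it passes only if it $4\eta$-fits.

{\em Proving.} Suppose that $\varphi(v)$ is true and that the edge of $v$ $2\eta$-fits $(X;\ell)$. Then $\|X^r-c_v\|\le8\alpha$. A prover who knows $v$ can reach a literal that is true for $v$. By Lemma~\ref{lem:code}(a), she wins each play with conditional probability at least $0.9$. She therefore wins the audit with probability $1-\xi$.

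{\em Challenging.} Let $\hat v=\Dec(\hat X^r)$, which is fixed before step (i). If $\varphi(\hat v)$ is false, the challenger can reach a literal that is false for $\hat v$. By Lemma~\ref{lem:code}(b), the prover then wins each play with conditional probability at most $0.6$. The challenger wins the audit with probability $1-\xi$.

{\em Rounding.} If $D(X)\le3\alpha-3\eta$, then $e(X)$ $\eta$-fits $(\hat X;s,d)$ for some label with $d\le D(X)+3\eta$. Indeed, round $\theta(X)$ to $s$ and then round $\|X-x(e(X),s)\|$ to $d$. This gives an $\eta/2$-fit for $X$, and the bound on $d$ holds because $x(e,\cdot)$ is $4$-Lipschitz.

Now consider the following deviation of Publisher. In round $j$ she looks for a label $\ell$ and an edge $e$ that $\eta$-fits $(\hat X_j;\ell)$. If they exist, she reports $\ell$ and the values of $Z(\ell,e)$. If this round is audited, she proves with the anchor of $e$ and wins with probability $1-O(\xi)$.

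If they do not exist, she reports $\bot$ and, if audited, challenges with $\hat v$. In this case no edge other than $e_0$ can $4\eta$-fit $X$ with Kibitzer's label. Such an edge would give $D(X)\le5\alpha/2+20\eta$ by Lemma~\ref{lem:map}(b), and rounding would give her a fit. So $\varphi(\hat v)$ is false with probability $1-\xi$, and again she wins with probability $1-O(\xi)$.

By Lemma~\ref{lem:estimate}, this deviation earns $1-O(\xi)$. The two utilities sum to one, so Kibitzer's utility under $\mu$ is at most $O(\xi)+\eps$.

Next consider a deviation of Kibitzer, which cannot affect play before the audit. If $\ell_J\ne\bot$, he challenges with $\hat v$. When the report is invalid, $\varphi(\hat v)$ is false with probability $1-\xi$, by testing. If $\ell_J=\bot$, he looks for a label $\ell$ with $d\le5\alpha/2$ and an edge $e\ne e_0$ that $\eta$-fits $(\hat X;\ell)$, and he proves with its anchor. When the report is invalid we have $D(X)<2\alpha$ and $e(X)\ne e_0$, so such a pair exists by rounding.

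This deviation earns at least $\avg_j\xi_j-O(\xi)$. Hence $\avg_j\xi_j\le O(\xi)+2\eps=O(\xi)$.
\end{proof}

\subsection{Analysis of the proposers}

Here all players follow $\mu$. Our goal is to show that each group can predict the reports. We begin by describing the play through the labels and a record of small entropy.

Let $v_j$ be the anchor of the edge $e$ that $4\eta$-fits $(X_j;\ell_j)$, and let $Z_j=Z(\ell_j,e)$. If $\ell_j=\bot$ or there is no such edge, let $v_j=\bot$ and $Z_j=o$. Let $E_j=\bot$ if $z_{j,k,i}=Z_j(w_{j,k,i})$ for all $k,i$, and otherwise let $E_j$ be the list of all the $z_{j,k,i}$. By Lemma~\ref{lem:map}(b),
\begin{equation}\label{eq:valid}
\text{report $j$ is valid}\quad\Longrightarrow\quad E_j=\bot,\quad z^*_j=Z_j(u^*),\quad\|Z_j-F(X_j)\|=O(\eta).
\end{equation}

For the analysis only, draw independent uniform coins $\omega_j=(p_j,\tau_j)\in\Omega\times[-1,1]$, and let $\beta_j=\mathrm{sign}(X_j(p_j)-\tau_j)$. Put
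\[
S_j=(v_j,E_j,\beta_j),\qquad\mF_j=(t,\omega_{\le j},\ell_{\le j},S_{\le j}).
\]
The values shown to group $k$ before round $j$ are determined by $\mF_{j-1}$ and $W_k$. Therefore $Y_{j,k}$ is a function of $(\mF_{j-1},W_k)$. Let $\bar X_j=\E[X_j\mid\mF_{j-1}]$ and $V_j=\E\|X_j-\bar X_j\|^2$.

\begin{lemma}[Small entropy]\label{lem:entropy}
We have $\avg_jV_j\le\eta$ and
\[
\Ent(t)+\sum_j\Ent(S_j\mid\mF_{j-1},\omega_j,\ell_j)\le\eta^3H/2 .
\]
\end{lemma}

\begin{proof}
Let $I_j=\avg_k\Inf(W_k;\,\omega_j,\ell_j,S_j\mid\mF_{j-1})$.

{\em Step 1: the variance.} Let $\bar Y_{j,k}=\E[Y_{j,k}\mid\mF_{j-1}]$. Averaging $\beta_j$ over $\tau_j$ gives $X_j(p_j)$, so
\[
V_j=\E\big[\beta_j\cdot(X_j-\bar X_j)(p_j)\big]=\avg_k\E\big[\beta_jY_{j,k}(p_j)-\beta_j\bar Y_{j,k}(p_j)\big].
\]
Given $\mF_{j-1}$, the $k$-th term compares two expectations of a $[-1,1]$-valued function of $W_k$ and $(p_j,\beta_j)$. One is under their joint law and the other is under the product of their laws. Pinsker's inequality and concavity give $V_j\le\sqrt{2I_j}$.

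{\em Step 2: the anchor.} Suppose that $v_j\ne\bot$, and let $r$ be the anchor block for $\ell_j$. Then $\|X_j^r-c_{v_j}\|\le8\alpha$, and hence
\[
\avg_k\|Y^r_{j,k}-c_{v_j}\|^2\le2-2\langle X^r_j,c_{v_j}\rangle\le16\alpha .
\]
By Markov's inequality and Lemma~\ref{lem:code}(c), $\Dec(Y^r_{j,k})=v_j$ for at least half of the groups $k$.

Now let $k$ be uniform and independent of everything else, and put $q_r(v)=\Pr[\Dec(Y^r_{j,k})=v\mid\mF_{j-1}]$. Let $\kappa_j$ be the KL divergence of the law of $(k,W_k)$ given $\mF_j$ from its law given $\mF_{j-1}$. Then $\E\kappa_j=I_j$. Fix a value of $\mF_j$ with $v_j\ne\bot$. The event $\Dec(Y^r_{j,k})=v_j$ has probability at least $1/2$ under the first law, and probability $q_r(v_j)$ under the second. By data processing,
\[
\ln\frac1{q_r(v_j)}\le2\kappa_j+2 .
\]

Define a guess $\bar v_j$ to be $\bot$ if $\ell_j=\bot$, and $\Dec(\bar X_j^r)$ otherwise. The guess is right when the report is valid and $\|X_j-\bar X_j\|<1/10$. So $b_j:=\Pr[v_j\ne\bar v_j]\le\xi_j+100V_j$. To describe $v_j$, first say whether the guess is right. If it is wrong, say whether $v_j=\bot$, and if not, encode $v_j$ using the distribution $q_r$. This gives
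\begin{equation}\label{eq:anchor}
\Ent(v_j\mid\mF_{j-1},\ell_j)\le h(b_j)+3b_j+2I_j .
\end{equation}

{\em Step 3: the other entries.} By \eqref{eq:valid} and Lemma~\ref{lem:valid},
\begin{equation}\label{eq:errors}
\avg_j\Ent(E_j)\le h(O(\xi))+O(\xi)MK_1\ln|\Sigma| ,
\end{equation}
which is as small as we wish, because $\xi$ is chosen after $M$. The bit $\beta_j$ differs from $\mathrm{sign}(\bar X_j(p_j)-\tau_j)$ with some probability $b'_j\le\sqrt{V_j}/2$. Hence
\begin{equation}\label{eq:beta}
\Ent(\beta_j\mid\mF_{j-1},\omega_j)\le h(b'_j).
\end{equation}

{\em Step 4: independence of the keys.} The keys are independent of each other and of $t$, and $\omega_j$ is independent of the keys and $\mF_{j-1}$. The chain rule therefore gives
\[
M\sum_jI_j=\sum_k\Inf(W_k;\mF_H)\le\Inf(W_1,\dots,W_M;\mF_H)\le\sum_j\Ent(\ell_j,S_j\mid\mF_{j-1},\omega_j).
\]
By \eqref{eq:anchor}--\eqref{eq:beta}, the right side is at most $(\ln|\Lambda|+6)H+2\sum_jI_j$. Thus
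\[
\avg_jI_j\le\frac{\ln|\Lambda|+6}{M-2}.
\]
The set $\Lambda$ does not depend on $M$. So taking $M$ large, and then $\xi$ small, makes the averages of $I_j$, $V_j$, $b_j$ and $b'_j$ arbitrarily small. Substitute this back into \eqref{eq:anchor}--\eqref{eq:beta}, and use the concavity of $h$ and $\Ent(t)\le\delta H$.
\end{proof}

A proposer does not see the record, but she can learn as well as someone who does.

\begin{lemma}[Prediction]\label{lem:predict}
There are predictions $y_{j,k}\in[-1,1]^\Omega$ with $\avg_j\E\|y_{j,k}-Z_j\|^2=O(\eta)$ for every $k$. Each $y_{j,k}$ depends only on $W_k$, on the labels and values shown to group $k$ before round $j$, and on coins that are independent of $t$ and of the play.
\end{lemma}

\begin{proof}
A {\em simulator} knows the coins $\omega$ and receives the labels one at a time. It draws $t$ from the mixture weights. On receiving $\ell_j$, it draws $S_j$ from the conditional law given $(\mF_{j-1},\omega_j,\ell_j)$, using its own simulated past. Before receiving $\ell_j$, it outputs the value of $\bar F_j:=\E[F(X_j)\mid\mF_{j-1}]$ on its simulated past. On pasts of probability zero it acts arbitrarily.

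Feed the real labels to a simulator. Given $t$, the play and $\omega$, let $P^*$ be the probability that it reproduces the real $(t,S_1,\dots,S_H)$. Then $\E\ln(1/P^*)$ is the sum of entropies bounded in Lemma~\ref{lem:entropy}. So $P^*\ge\exp(-\eta^2H/2)$ with probability at least $1-\eta$. Take $G=\lfloor\exp(\eta^2H)\rfloor$ simulators with independent coins. With probability $1-O(\eta)$, one of them reproduces the real record.

Form a table whose experts are these simulators. Its target $a_{j,i}$ is $Z_j$ if $E_j=\bot$, and otherwise it is the constant function $z_{j,k,i}$. In both cases $a_{j,i}(w_{j,k,i})=z_{j,k,i}$. So group $k$ can run the learner with rate $\eta$, and we let $y_{j,k}$ be its prediction.

Fix $\omega$ and the coins of the simulators, which are independent of $W_k$. If simulator $g$ reproduces the record, then the table is determined by $g$ and the labels. This leaves at most $G|\Lambda|^H$ tables. With probability $1-\exp(-H)$, the conclusion of Lemma~\ref{lem:key} holds for all of them. Therefore
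\[
\avg_j\E L_j(y_{j,k})\le\avg_j\E L_j(\bar F_j)+O(\eta).
\]
When report $j$ is valid, $L_j(y)=\|y-Z_j\|^2$. Applying Lemma~\ref{lem:map}(c) to two copies of $X_j$ that are independent given $\mF_{j-1}$, we get $\E\|F(X_j)-\bar F_j\|^2=O(V_j)$. Together with \eqref{eq:valid}, this yields
\[
\avg_j\E\|y_{j,k}-Z_j\|^2\le O\Big(\eta+\avg_j(V_j+\xi_j)\Big)=O(\eta).\qedhere
\]
\end{proof}

\subsection{Reduction}

Algorithm~\ref{alg} decodes every possible state. There are $T\cdot2^{O(H)}$ of them, so it runs in polynomial time.

\begin{algorithm}[!htbp]
\caption{Reduction}\label{alg}
\begin{algorithmic}[1]
\State {\bf Input}: the components of an $\eps$-CCE of $\Gamma$ of rank $T\le\exp(\delta H)$
\For{all $t\in[T]$, $j\in[H]$, group keys, and announcements before round $j$}
\State Compute the state $X_j$ and the vertices $\Dec(X_j^1)$, $\Dec(X_j^2)$
\If{one of these vertices, or one of their neighbours, is a solution}
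\State \Return that solution
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:reduction}
Algorithm~\ref{alg} returns a solution.
\end{lemma}

\begin{proof}
If a state is solved, then one of its first two blocks is within $20\alpha<1/4$ of the codeword of a solution or of a neighbour of a solution. The algorithm then succeeds by Lemma~\ref{lem:code}(c). It remains to refute \eqref{eq:unsolved}.

The point $u^*$ is uniform and independent of $(X_j,Z_j)$. By Jensen's inequality, \eqref{eq:valid} and Lemma~\ref{lem:map}(d), the expected squared error of the scored proposer of round $j$ is at least
\[
\E(X_j(u^*)-z^*_j)^2-O(\xi)\ \ge\ \E\|X_j-Z_j\|^2-O(\xi+\xi_j)\ \ge\ \gamma^2-O(\eta+\xi_j).
\]

For a proposer of round $j$ and group $k$, consider the randomized deviation that answers $y_{j,k}(u)$, rounded to $\Sigma$. She is paid only if she is scored, and in that case she has not moved before stage 5. Her deviation therefore changes neither the probability that she is scored, nor the earlier play in that event.

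Consequently, we can add up the gains of all these unilateral deviations by evaluating them on the play of $\mu$. With the new answers, the expected squared error of the scored proposer of round $j$ is at most
\[
2\avg_k\E\|y_{j,k}-Z_j\|^2+O(\eta+\xi_j).
\]
By Lemmas~\ref{lem:valid} and~\ref{lem:predict}, the gains sum to at least $H(\gamma^2-O(\eta))/4\ge H\gamma^2/8$. There are $MRH$ proposers, so one of them gains at least $\gamma^2/(8MR)>\eps$. This is impossible in an $\eps$-CCE.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rank} and~\ref{thm:main}]
Since $N=2^{O(H)}$, there is an absolute constant $c>0$ with $N^c\le\exp(\delta H)$. Lemmas~\ref{lem:eol} and~\ref{lem:reduction} now give Theorem~\ref{thm:rank}. For Theorem~\ref{thm:main}, run the dynamics on $\Gamma$ for $\lfloor N^c\rfloor$ iterations and give its outputs to Algorithm~\ref{alg}. This solves End-of-Line in polynomial time.
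\end{proof}

\begin{thebibliography}{CDF$^+$26}
\small
\bibitem[ABN$^+$92]{ABNNR92} N. Alon, J. Bruck, J. Naor, M. Naor, and R. Roth. Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs. {\em IEEE Trans. Inf. Theory}, 1992.
\bibitem[ADF$^+$26]{ADF26} I. Anagnostides, C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, and B. H. Zhang. Fixed sets and the hardness of computing correlated equilibria. arXiv:2610.28141, 2026.
\bibitem[AKSZ24]{AKSZ24} I. Anagnostides, A. Kalavasis, T. Sandholm, and M. Zampetakis. On the complexity of computing sparse equilibria and lower bounds for no-regret learning in games. {\em ITCS}, 2024.
\bibitem[BCI$^+$10]{BCI10} C. Borgs, J. Chayes, N. Immorlica, A. T. Kalai, V. Mirrokni, and C. Papadimitriou. The myth of the folk theorem. {\em Games Econ. Behav.}, 2010.
\bibitem[BRS11]{BRS11} B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. {\em FOCS}, 2011.
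\bibitem[CBL06]{CBL06} N. Cesa-Bianchi and G. Lugosi. {\em Prediction, Learning, and Games}. Cambridge University Press, 2006.
\bibitem[CDF$^+$26]{CDFGP26} F. Chen, C. Daskalakis, G. Farina, N. Golowich, and C. Platanos. On the computation of sparse equilibria in normal-form games. arXiv:2612.12219, 2026.
\bibitem[DDFG24]{DDFG24} Y. Dagan, C. Daskalakis, M. Fishelson, and N. Golowich. From external to swap regret 2.0: An efficient reduction for large action spaces. {\em STOC}, 2024.
\bibitem[Ete21]{Ete21} K. Etessami. The complexity of computing a (quasi-)perfect equilibrium for an $n$-player extensive form game. {\em Games Econ. Behav.}, 2021.
\bibitem[FGK23]{FGK23} D. Foster, N. Golowich, and S. Kakade. Hardness of independent learning and sparse equilibrium computation in Markov games. {\em ICML}, 2023.
\bibitem[FK97]{FK97} U. Feige and J. Kilian. Making games short. {\em STOC}, 1997.
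\bibitem[FLLK22]{FLLK22} G. Farina, C.-W. Lee, H. Luo, and C. Kroer. Kernelized multiplicative weights for 0/1-polyhedral games. {\em ICML}, 2022.
\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. {\em J. ACM}, 2009.
\bibitem[HLW06]{HLW06} S. Hoory, N. Linial, and A. Wigderson. Expander graphs and their applications. {\em Bull. AMS}, 2006.
\bibitem[HPV89]{HPV89} M. Hirsch, C. Papadimitriou, and S. Vavasis. Exponential lower bounds for finding Brouwer fixed points. {\em J. Complexity}, 1989.
\bibitem[New91]{New91} I. Newman. Private vs.\ common random bits in communication complexity. {\em Inf. Process. Lett.}, 1991.
\bibitem[NZ96]{NZ96} N. Nisan and D. Zuckerman. Randomness is linear in space. {\em JCSS}, 1996.
\bibitem[Ope26]{Ope26} OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, 2026.
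\bibitem[Pap94]{Pap94} C. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. {\em JCSS}, 1994.
\bibitem[PR24a]{PR24} B. Peng and A. Rubinstein. The complexity of approximate (coarse) correlated equilibrium for incomplete information games. {\em COLT}, 2024.
\bibitem[PR24b]{PR24b} B. Peng and A. Rubinstein. Fast swap regret minimization and applications to approximate correlated equilibria. {\em STOC}, 2024.
\bibitem[Rub16]{Rub16} A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. {\em FOCS}, 2016.
\bibitem[Zuc97]{Zuc97} D. Zuckerman. Randomness-optimal oblivious sampling. {\em Random Struct. Algorithms}, 1997.
\end{thebibliography}

\appendix
\section{Missing proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:eol}]
In the standard problem~\cite{Pap94}, we are given circuits $S,P$ with $P(0)=0\ne S(0)$. We seek $x$ with $P(S(x))\ne x$, or $x\ne0$ with $S(P(x))\ne x$.

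Let $C_+$ and $C_-$ be the composed circuits $P\circ S$ and $S\circ P$, each with $g\ge2$ gates. Use the vertices $(x,i,\tau)$, where $-g\le i\le g$ and $\tau$ lists the values of the first $|i|$ gates of $C_{\mathrm{sign}(i)}$ on input $x$, padded with zeros. All other strings are isolated. Join $(x,i,\cdot)$ to $(x,i+1,\cdot)$ for $i<g$. Join $(x,g,\cdot)$ to $(y,-g,\cdot)$ when $S(x)=y$ and $P(y)=x$.

For each $i$, being a vertex is a conjunction of gate checks. An edge of the first kind writes or erases one gate. For an edge of the second kind, the condition can be read off either endpoint, and the two endpoints hold the same gate values in a different order. So all the required functions have polynomial-size formulas. The vertex $v_0=(0,-g,\cdot)$ is a source, and every other endpoint gives a solution of the original instance.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
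Let $L=\log_2n$, $Q_0=[n]$, $Q_{l+1}=Q_l\times\mathbb F_2^{d_0}$ and $Q=Q_L$. Place an expander from Lemma~\ref{lem:expander} on each $Q_l$, and write $p[m]$ for the $m$-th neighbour of $p$. Define words over $\mathbb F_2$ by
\[
f_0=v,\qquad f_{l+1}(p,z)=\sum_mz_mf_l(p[m]),
\]
and put $c_v=(-1)^{f_L}$. Then $|Q|=n2^{d_0L}=\poly(n)$.

The game $\mathcal D(i,b)$ starts from the claim $f_0(i)=b$. Given a claim $f_l(q)=b$ with $l<L$, Nature draws a uniform pair $(p,m)$ with $p[m]=q$ and a uniform $z$. Let $z'$ be $z$ with bit $m$ flipped. The prover claims values for $f_{l+1}(p,z)$ and $f_{l+1}(p,z')$ that sum to $b$, and the challenger selects one of the two claims. A claim $f_L(q)=b$ is a leaf with sign $(-1)^b$.

We first show that for all strategies and every $\psi:Q\to[0,\infty)$, the final position $q$ satisfies
\begin{equation}\label{eq:smooth}
\E\,\psi(q)\le4\|\psi\|.
\end{equation}
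Let $\psi_L=\psi$ and $\psi_l(q)=\E\max\{\psi_{l+1}(p,z),\psi_{l+1}(p,z')\}$. The left side of \eqref{eq:smooth} is at most $\psi_0(i)$. Put $m_L=0$, $\phi_l=\max\{\psi_l-m_l,0\}$ and $m_l=m_{l+1}+2\avg\phi_{l+1}$.

Let $A$ be the averaging operator of the expander on $Q_l$, and let $\bar\phi(p)=\avg_z\phi_{l+1}(p,z)$. Since both $z$ and $z'$ are uniform, $\psi_l\le m_{l+1}+2A\bar\phi$. Hence $\phi_l\le2|A\bar\phi-\avg\bar\phi|$, and so $\|\phi_l\|\le\|\phi_{l+1}\|/4$. It follows that $m_0\le\frac83\|\psi\|$ and $\phi_0(i)\le\sqrt n\,4^{-L}\|\psi\|\le\|\psi\|$. This proves \eqref{eq:smooth}.

For (a), the prover makes only true claims. She loses with probability $\E|Y(q)-c_v(q)|/2$, and \eqref{eq:smooth} applies.

For (b), consider the value of a claim for the prover when playing against $Y'$. The values of two opposite claims sum to at most one. This holds at the leaves. At an inner step, any two splits of opposite claims disagree at one of the two positions, and the challenger may select that position in both games. So it holds everywhere, by induction.

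Let $\Dec(Y')_i$ be a bit whose opposite has value at most $1/2$. It is computed by backward induction. The challenger uses a strategy that is optimal against $Y'$. By \eqref{eq:smooth}, replacing $Y'$ by $Y$ changes the winning probability by at most $2\|Y-Y'\|$.

The first part of (c) follows from (a) and (b) with $Y'=Y$. The second follows by considering the midpoint of $c_v$ and $c_w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:map}]
Path points are $4$-Lipschitz in their position along a curve, and $\Psi$ is $O(1)$-Lipschitz in the position and in $d$. For $e\ne e'$, the anchor block gives $\|x(e,s)-x(e',s)\|\ge1/4$. We also need the following separation property, for an absolute constant $\rho>0$ that does not depend on $\alpha$:
\begin{itemize}
\item[$(*)$] Two path points at distance at most $\rho$ lie on the same curve, at most $1/10$ apart along it.
\end{itemize}
Indeed, if $x(e,s)$ and $x(e',s')$ are this close, the last two blocks show that $|s-s'|\le\rho$ modulo $1$. If $|s-s'|\le\rho$, then $\|x(e,s)-x(e',s)\|\le5\rho$, so $e=e'$. Otherwise, say $s\ge1-\rho$ and $s'\le\rho$. Then $\|x(e,1)-x(e',0)\|\le9\rho$, so the head of $e$ is the tail of $e'$. This proves $(*)$. We choose $\alpha\le\rho/15$.

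(a) Two fitting edges would give path points with the same $s$ at distance at most $8\alpha<1/4$, so the edges are equal. If an edge fits, then $(\avg X^3,\avg X^4)$ is within $8\alpha$ of the unit circle. Hence $|\theta(X)-\theta(X')|=O(\|X-X'\|)$ modulo $1$. The distance condition follows from the triangle inequality.

(b) The edge $e$ contains no solution, because $\|X-x(e,s)\|\le4\alpha$. So if $e\ne e_0$, we can move $x(e,s)$ by at most $\tau$ along its curve to reach phase $\theta(X)$. This gives $D(X)\le d+5\tau\le8\alpha$.

If $D(X)>8\alpha$, it follows that $e=e_0$, and both $\Psi(e,s,d)$ and $F(X)$ equal $o$. If $D(X)\le8\alpha$, then $x(e(X),\theta(X))$ is within $12\alpha$ of $x(e,s)$. By $(*)$ and the phase condition, these two points are at most $\tau$ apart along their curve. Hence $|D(X)-d|\le5\tau$, and the Lipschitz property of $\Psi$ applies.

(c) If $D(X)$ and $D(X')$ are both at least $2\alpha$, then both images are $o$. Otherwise, say $D(X)<2\alpha$. Then $e(X)$ $0$-fits $(X;\theta(X),D(X))$. If $\|X-X'\|$ is below a small absolute constant, apply (a) and then (b) to $X'$. If not, the claim is trivial.

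(d) Suppose that $\|X-F(X)\|<\gamma$, where $\gamma$ is small in terms of $\alpha$. Let $x=x(e(X),\theta(X))$, and write $F(X)=\lambda x'+(1-\lambda)o$ as in the definition.

First suppose that $F(X)\in\{x',o\}$. Then $F(X)$ is a path point on an edge other than $e_0$. By (a) and (b) with $d=0$, we get $D(X)=O(\gamma)$. Thus $\lambda=1$ and $\sigma(D(X))\ge1/8$. Since $e(X)$ contains no solution, $F(X)$ is at least $1/8$ away from $x$ along the curve. But $\|x-F(X)\|=O(\gamma)$, which contradicts $(*)$.

Otherwise $\alpha<D(X)<2\alpha$ and $x'\ne o$. Since $e(X)$ contains no solution, $x'$ lies exactly $1/4$ behind $x$. The last two blocks of $x$ and $x'$ are therefore orthogonal unit vectors in the plane. We have $\|x-F(X)\|\le3\alpha$, and projecting the last two blocks onto those of $x$ gives $\lambda\le6\alpha$. Hence $\|x-o\|\le3\alpha+2\lambda\le15\alpha$. By $(*)$, $x$ is within $1/10$ of $o$ along the curve. This forces $x'=o$, a contradiction.
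\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $g^*$ be an expert with the smallest total true loss. By convexity and Lemma~\ref{lem:mwu},
\[
\sum_j\hat L_j(y_j)\le\sum_j\hat L_j(f_{g^*,j})+3\eta H .
\]
It suffices to show that, both for the learner and for $g^*$, the total true loss and the total empirical loss differ by $O(\eta)H$.

Split the rounds into windows of length $\Delta=\lceil\kappa\ln H\rceil$, where $\kappa\le10^{-3}$ is a constant chosen at the end. A last incomplete window contributes $o(H)$, and we ignore it. Let $m$ be a power of two in $[H^{1/10},2H^{1/10})$.

{\em The key.} Using Lemma~\ref{lem:sampler}, $O(H)$ bits select a list $\mathcal B$ of points of $\Omega$ and a list $\mathcal S$ of index sequences in $[m]^{K\Delta}$. Both lists have length $\poly(H)$, and we repeat entries so that $|\mathcal B|\ge m$. For each window, $O(\log H)$ further bits select a list $\mathcal A$ of $m$ pairwise independent entries of $\mathcal B$, and a uniform sequence from $\mathcal S$. This sequence indexes the points of the window within $\mathcal A$. The key has $O(H)$ bits in total.

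We write $L_j^{\mathcal B}$ and $L_j^{\mathcal A}$ for the true loss with $\Omega$ replaced by the corresponding list.

{\em Step 1: from $\Omega$ to $\mathcal B$.} Put $\phi_{g,g',j}=\avg_i(f_{g,j}-a_{j,i})(f_{g',j}-a_{j,i})$, a function from $\Omega$ to $[-4,4]$. The loss of a mixture with weights $w$ is the mean of $\E_{g,g'\sim w}\,\phi_{g,g',j}$. There are $G^2H$ such functions. So, except with probability $\exp(-(C+1)H)$, the list $\mathcal B$ estimates all their means within $\eta$. Then $|L_j-L_j^{\mathcal B}|\le\eta$ for all mixtures. Fix such a list $\mathcal B$.

{\em Step 2: from $\mathcal B$ to $\mathcal A$.} Condition on everything before a given window. Let $w$ be the learner's weights at its start, and let $w'$ be the average of $w$ and the point mass on $g^*$. Throughout the window, the learner's weights and this point mass are both at most $2\exp(4\Delta)w'$. So, whichever index sequence is drawn, the difference $|L_j^{\mathcal A}-L_j^{\mathcal B}|$ for the learner and for $g^*$ is at most
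\[
4\exp(8\Delta)\,\E_{g,g'\sim w'}\Big|\avg_{\mathcal A}\phi_{g,g',j}-\avg_{\mathcal B}\phi_{g,g',j}\Big| .
\]
By pairwise independence, this has expectation at most $16\exp(8\Delta)/\sqrt m$. By Markov's inequality, it is at most $\eta$ in every round of the window, except with probability $H^{-1/30}$.

{\em Step 3: from $\mathcal A$ to the points.} A {\em small table} has $\Delta$ rounds, domain $[m]$, $m$ experts for the learner, and one extra expert that is used only for comparison. All its entries are multiples of $1/H$. There are at most $(2H+1)^{(m+1+K)m\Delta}\le\exp(H)$ small tables.

Call an index sequence {\em bad} for a small table if, for its learner or for its extra expert, the total true and empirical losses differ by more than $\eta\Delta$. The prediction in a round depends only on the indices of earlier rounds. So by Azuma's inequality, a uniform sequence is bad with probability at most $p_0=4\exp(-\eta^2K\Delta/8)$. Except with probability $\exp(-(C+1)H)$, for every small table at most a fraction $p_0+1/H$ of $\mathcal S$ is bad. Fix such a list $\mathcal S$.

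We now approximate the real window by a small table. Restrict the real table to the window and to $\mathcal A$, and draw $m$ experts independently from $w$. For a fixed index sequence, round and point, the real prediction is a ratio of two $w$-averages of numbers in $[-1,1]$. Its denominator is at least $\exp(-4\Delta)$. There are $\exp(O(\log^2H))$ such averages. By Hoeffding's inequality, some draw of the experts approximates all of them within $m^{-1/4}$. This changes each prediction by $O(\exp(4\Delta)m^{-1/4})=o(1)$.

Add $g^*$ as the extra expert and round all entries to multiples of $1/H$, which changes predictions by a further $O(\Delta/H)$. The resulting small table is fixed before the index sequence is drawn. In each round, its true and empirical losses are within $o(1)$ of the real $L_j^{\mathcal A}$ and $\hat L_j$.

{\em Conclusion.} Say that a window {\em fails} if the bound of Step 2 fails, or if its index sequence is bad for its small table. Given the past, this has probability at most $p=p_0+2H^{-1/30}$. Choose $K$ large and $\kappa$ small, so that $p\le\exp(-(C+2)\Delta/\eta)$. Then the probability that at least $\eta H/\Delta$ windows fail is at most
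\[
2^{H/\Delta}p^{\eta H/\Delta}\le\exp(-(C+1)H).
\]
A failed window contributes at most $4\Delta$ to each difference between true and empirical loss, and any other window contributes $O(\eta)\Delta$. The three exceptional probabilities sum to less than $\exp(-CH)$.
\end{proof}

\end{document}
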